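\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist{noitemsep}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\swapnumbers
\theoremstyle{definition}
\newtheorem{para}{}[subsection]
\newtheorem{example}[para]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Dm}{\mathsf{D}^{\mathrm{micro}}}
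\newcommand{\sM}{\mathsf{M}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\Coh}{\mathsf{Coh}_{\mathcal N}}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\hss}{\textnormal{-ss}}
\newcommand{\Bun}{\mathcal{B}\mathit{un}}
\newcommand{\Higgs}{\mathcal{H}\mathit{iggs}}
\newcommand{\Conn}{\mathcal{C}\mathit{onn}}
\newcommand{\CL}{\mathrm{CL}_{\mathbb Q}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\tot}{\mathrm{tot}}
\DeclareMathOperator{\Sg}{SS}
\DeclareMathOperator{\HL}{HL}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}

\title{Semiorthogonal decompositions for D-modules on stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decompose the derived category of all D-modules on a smooth stack along the
Harder--Narasimhan stratification of its cotangent stack. The summands are
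microlocal categories of semistable loci, embedded by Eisenstein series. The
result applies to smooth stacks with good moduli spaces, where it yields
wall-crossing equivalences, and to the stack of $G$-bundles on a curve. In the
latter case, the de~Rham geometric Langlands equivalence carries it to the window
decomposition of Bu, P\u{a}durariu and Toda. This proves their conjecture
identifying quasi-BPS categories of flat connections with microlocal categories
of semistable Higgs bundles, for every reductive group and every genus.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

\begin{para}
Let $C$ be a connected smooth projective curve of genus $g$ over $\C$, and let
$G$ be a connected reductive group with Langlands dual $G^\vee$. The de~Rham
geometric Langlands theorem \cite{GLC} gives an equivalence
\[
  \mathbb L_G\colon \D(\Bun_G)^{\cp}\simeq \Coh(\Conn_{G^\vee})
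\]
between compact D-modules on the stack of $G$-bundles and coherent sheaves with
nilpotent singular support on the stack of $G^\vee$-connections.

Bu, P\u{a}durariu and Toda \cite{BPT} decomposed the right-hand side into
parabolic inductions of \emph{window subcategories}
$\sW_{L^\vee}(\chi)\subset\Coh(\Conn_{L^\vee})$, also called \emph{quasi-BPS
categories}. These are cut out by weight conditions. They predicted that on the
left-hand side, this decomposition comes from the Harder--Narasimhan
stratification of $\Higgs_G=\mathrm T^*\Bun_G$.

For a conical open substack $\cU\subset\Higgs_G$, let $\Dm(\cU)$ be the quotient
of $\D(\Bun_G)$ by the objects whose singular support avoids $\cU$. With the roles
of $G$ and $G^\vee$ exchanged, \cite[Conjecture~4.4.9]{BPT} asserts that
\begin{equation}\label{eq-conj}
  \sW_{G^\vee}(-w)\simeq \Dm(\Higgs_G(w)^{\sst})^{\cp}
  \qquad\text{for all } w\in\pi_1(G)^{\mathrm{free}} .
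\end{equation}
We prove this conjecture, together with the decomposition of $\D(\Bun_G)$
predicted in \cite[\S4.4.8]{BPT}. Both are deduced from a structure theorem for
D-modules on smooth stacks.
\end{para}

\begin{para}
For vector bundles of rank $r$ and degree $d$, the decomposition reads
\[
  \D(\Bun_{r,d})^{\cp}=\Bigl\langle\,
  \Dm\Bigl(\prod_{i=1}^k\Higgs_{r_i,d_i}^{\sst}\Bigr)^{\cp}
  \Bigm| \frac{d_1}{r_1}>\dots>\frac{d_k}{r_k}\,\Bigr\rangle ,
\]
where $(r,d)=\sum_i(r_i,d_i)$. When $r$ and $d$ are coprime,
$\Higgs_{r,d}^{\sst}$ is a $\Gm$-gerbe over Hitchin's smooth moduli space. The
equivalence \eqref{eq-conj} then identifies the part of the Langlands
correspondence that lives on this space.
\end{para}

\begin{para}
We review earlier work. Drinfeld and Gaitsgory \cite{DGcg} constructed
recollements of $\D(\Bun_G)$ along suitable unions of Harder--Narasimhan strata of
$\Bun_G$ itself. When $g\le1$, these strata pull back to those of $\Higgs_G$, and
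\cite[\S4.4.8]{BPT} explains how \eqref{eq-conj} follows. When $g\ge2$, a stable
Higgs bundle can have an unstable underlying bundle, so the problem is microlocal.

McGerty and Nevins \cite{MN} constructed microlocal recollements for stacks
exhausted by quotients, starting from Kirwan--Ness stratifications of the
cotangent bundles of the charts. They left the structure of the subquotients, and
a detailed treatment of $\Bun_G$, to future work. The identification of the
subquotients is the main point of the present paper, and our proofs do not use
\cite{MN}.

On the commutative side, Harder--Narasimhan decompositions of \emph{limit
categories}, which are proposed classical limits of categories of D-modules, are
due to P\u{a}durariu and Toda \cite{PT} and Toda \cite{Toda}.
\end{para}

\subsection{Main results}

\begin{para}
The first main result, Theorem~\ref{thm-main}, concerns a smooth stack $\cY$ whose
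cotangent stack has a suitable $\Theta$-stratification. The centre of each stratum
is an open substack $\cZ_\lambda\subset\mathrm T^*\cY_\lambda$, where $\cY_\lambda$
is a stack of graded points. We show that the constant term functor is a
$t$-exact equivalence from the subquotient of $\D(\cY)$ attached to the stratum
onto $\Dm(\cZ_\lambda)$, and that
\[
  \D(\cY)^{\cp}=\bigl\langle\,\Dm(\cZ_\lambda)^{\cp}\bigm|\lambda\,\bigr\rangle .
\]
No holonomicity is assumed. The theorem applies to smooth stacks with good moduli
spaces, without any symmetry condition (Theorem~\ref{thm-gms}), and to $\Bun_G$
(Theorem~\ref{thm-bun}). In particular, a D-module on $\Bun_G$ is microsupported
on unstable Higgs bundles if and only if it is generated by Eisenstein series of
destabilizing degrees.
\end{para}

\begin{para}
The second main result, Theorem~\ref{thm-langlands}, states that $\mathbb L_G$
matches this decomposition with that of \cite{BPT}, term by term. It contains
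\eqref{eq-conj}. Only this theorem and Corollary~\ref{cor-spectral} use the
Langlands equivalence or the decomposition of \cite{BPT}.
\end{para}

\begin{para}
There are three further consequences.
\begin{itemize}
\item Simple D-modules are classified by a Harder--Narasimhan type together with a
microlocally semistable simple D-module on the corresponding stack of graded points
(Corollary~\ref{cor-simple}).
\item Cuspidal D-modules on $\Bun_G$ embed fully faithfully into
$\Dm(\Higgs_G^{\sst})$ (Corollary~\ref{cor-cusp}).
\item For a connected reductive group acting on a smooth affine variety, all generic
stability conditions give equivalent microlocal categories
(Theorem~\ref{thm-wall}). For conical symplectic resolutions, such equivalences
are studied in \cite{BPW,BL,LoWC}. Here the moment map need not be flat, and the
quotients need not be smooth.
\end{itemize}
\end{para}

\begin{para}
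The proof rests on a local theorem about Braden's hyperbolic localization
\cite{Braden,DGbr}. This functor can kill a D-module at a point of its singular
support. We show that it cannot do so, and is moreover exact, if the singular
support is isotropic in the directions of non-zero weight. We then observe that
every $\Theta$-stratum of a cotangent stack has this isotropy property, however
singular it is. Constant terms therefore detect the least unstable part of any
singular support, and this forces generation by Eisenstein series.

We do not treat twisted D-modules, and we do not construct the degeneration to
limit categories expected in \cite[\S4.4.8]{BPT}.
\end{para}

\begin{para}
In \S\ref{sec-local} we prove the local theorem. In \S\ref{sec-smooth} we deduce
the general decomposition and apply it to stacks with good moduli spaces. In
\S\ref{sec-bun} we treat $\Bun_G$, where one must also control the boundary of
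Drinfeld's compactification, and we prove \eqref{eq-conj}.
\end{para}

\subsection*{Notations and conventions}

\begin{itemize}
\item Apart from the derived stacks $\Conn$, all stacks are classical, locally of
finite type over $\C$, with affine diagonal. In particular, $\mathrm T^*\cY$ is the
classical cotangent stack.
\item $\D(\cY)$ is the cocomplete dg-category of D-modules \cite{DGfin}. Functors
are derived, and $h^![-\dim h]$ is $t$-exact for smooth $h$. We write $\mathbb D$
for Verdier duality and $(-)^{\cp}$ for compact objects.
\item In a semiorthogonal decomposition, there are no morphisms from right to left.
\item $\Gm$ acts on functions by $(t\varphi)(y)=\varphi(t^{-1}y)$. Subscripts such
as $V_{<0}$ denote sums of weight spaces.
\end{itemize}

\section{The local case}\label{sec-local}

\subsection{The statement}

\begin{para}[Singular supports]
For a D-module $F$ on a smooth variety $Y$, let $\Sg(F)\subset|\mathrm T^*Y|$ be
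the union of the characteristic varieties of its coherent submodules. For a
complex, take the union over all cohomology sheaves. This set is conical and
stable under specialization. We use the following facts.
\begin{enumerate}[label=(S\arabic*)]
\item The D-modules whose singular support avoids a given point form a Serre
subcategory closed under colimits.
\item If $h$ is smooth, then $\Sg(h^!F)=dh^*\Sg(F)$. If $h$ is a closed immersion,
then $\Sg(h_*F)=(dh^*)^{-1}\Sg(F)$.
\item If $h$ is projective and $\xi$ is a $\C$-point of $\Sg(h_*F)$ over $y$, then
$dh_u^*\xi\in\Sg(F)$ for some $u\in h^{-1}(y)$.
\end{enumerate}
For coherent modules, see \cite[Chapter~2]{HTT}. The last two statements extend to
all complexes by (S1), as the functors are continuous and of finite amplitude.

By (S2), singular support is defined on smooth stacks. On a singular scheme, we
embed locally into a smooth one and take the image of the singular support in the
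Zariski cotangent spaces at $\C$-points; compare \cite[Appendix~E.6]{AGK}. By
(S2), this is independent of the embedding and compatible with smooth pullback,
so it extends to singular stacks. Property (S3) still holds when the source is
singular.
\end{para}

\begin{para}[The setting]
Let $Y$ be a smooth affine scheme with a $\Gm$-action, with fixed locus $Y^0$ and
attractor $Y^+$. We call $Y$ \emph{standard} if $Y^0$ is connected and there is an
equivariant \'etale map
\[
  Y\longrightarrow Y^0\times V^+\times V^-
\]
which is the identity on $Y^0$, and for which $Y^+$ is the preimage of
$Y^0\times V^+$ and maps isomorphically onto it. Here $V^+$ and $V^-$ are
representations with positive and negative weights. Put $n_\pm=\dim V^\pm$ and
$n=n_++n_-$.

With $i\colon Y^+\to Y$ and $\pi\colon Y^+\to Y^0$ the natural maps,
\emph{hyperbolic localization} is the functor $\HL=\pi_*i^!$. We identify
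$\mathrm T^*Y^0$ with the fixed locus of $\mathrm T^*Y$.
\end{para}

\begin{theorem}\label{thm-local}
Let $Y$ be standard, let $F\in\D(Y)$ be pulled back from $Y/\Gm$, and let $z$ be a
$\C$-point of $\mathrm T^*Y^0$.
\begin{enumerate}
\item If $F$ is coherent, so is $\HL F$. If $z\notin\Sg(F)$, then
$z\notin\Sg(\HL F)$.
\item Suppose that near $z$, the set $\Sg(F)$ lies in a $\Gm$-invariant locally
closed subscheme $S\ni z$ such that $(T_zS)_{\neq0}$ is isotropic. Put
$r=\dim(T_zS)_{<0}$. Then for all $k$,
\[
  z\in\Sg(\mathrm H^kF)\iff z\in\Sg(\mathrm H^{k+r-n_+}\HL F).
\]
\end{enumerate}
\end{theorem}

\noindent
Here $T_zS$ is the Zariski tangent space. The proof is given in
\S\ref{ss-pf-local}.

\subsection{An example}

\begin{example}
Let $Y=\mathbb A^1$ with weight $1$, and let $z=0$. For $F=\mathcal O_Y$, take $S$
to be the zero section. Then $r=0$, and $\HL F$ is a line in degree $-1$. For the
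delta module at $0$, take $S$ to be the cotangent fibre. Then $r=1$, and $\HL F$ is
a line in degree $0$.

The $!$-extension of $\mathcal O_{\Gm}$ is killed by $\HL$, although its singular
support contains $z$. That singular support is the union of the two lines, whose
tangent space at $z$ is not isotropic.
\end{example}

\subsection{Proof of the statement}\label{ss-pf-local}

\begin{para}[The Koszul complex]\label{para-koszul}
Let $A$ and $B$ be the rings of differential operators on $Y$ and $Y^0$. The
\'etale map gives an inclusion $B\subset A$. Let $a_1,\dots,a_n\in A$ consist of a
weight basis of the constant vector fields on $V^+$ and a weight basis of the
linear functions on $V^-$. Each $a_i$ has some weight $m_i>0$. Let $b_i$, of weight
$-m_i$, be the conjugate functions and vector fields, normalized by
$[a_i,b_j]=\delta_{ij}$. All these elements commute with $B$, and
\begin{equation}\label{eq-koszul}
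  \HL F\simeq K(a;F)[-n_-],
\end{equation}
where $K(a;F)$ is the Koszul complex of the commuting operators $a_i$, in degrees
$[-n,0]$.

Let $F$ be a coherent, strongly equivariant $A$-module. Its weight grading is given
by the operator $c-\sum m_ia_ib_i$, where $c$ is the sum of the weights of $V^+$.
Give the $i$-th Koszul generator $\epsilon_i$ the weight $m_i$. Then the
differential $\partial$ preserves weights, and a direct computation gives
\begin{equation}\label{eq-homotopy}
  \Bigl[\partial,\ \sum_i m_ib_i\epsilon_i\Bigr]=c-m
  \qquad\text{on } K(a;F)_m .
\end{equation}
So only the weight $c$ contributes to cohomology.
\end{para}

\begin{para}[Completions]
Let $A_\hbar\supset B_\hbar$ be the Rees algebras of the order filtrations. We keep
the notation $a_i,b_i$ for the corresponding elements of $A_\hbar$, so that now
$[a_i,b_j]=\hbar\delta_{ij}$, and also for their symbols. Let $M$ be the Rees module
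of a good filtration of $F$ generated by weight vectors. Then
\eqref{eq-homotopy} holds for $M$, with $\hbar(c-m)$ on the right.

Let $\widehat A$, $\widehat B$ and $\widehat M$ be the completions at the maximal
ideals defined by $\hbar=0$ and the point $z$. These ideals are generated by
centralizing sequences. Hence the completed rings are Noetherian and flat, and
completion of finitely generated modules is exact and given by tensor product
\cite{McC}; see \cite[\S2.4]{LoW} for this technique. The ring $\widehat A$ is the
formal Weyl algebra $\widehat B[[a,b]]$. The module $\widehat M$ is
$\hbar$-torsion-free, and it is non-zero exactly when $z\in\Sg(F)$.

The module $\widehat M$ is the product of its weight spaces. For any such module
$Q$, put
\[
  Q^\circ=\bigoplus_m Q_m[\hbar^{-1}] .
\]
This operation is exact, and kills $\hbar$-torsion modules.
\end{para}

\begin{lemma}\label{lem-completion}
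The $B$-modules $\mathrm H^kK(a;F)$ are finitely generated, and
\[
  z\in\Sg(\mathrm H^kK(a;F))\iff \mathrm H^kK(a;\widehat M^\circ)\neq0 .
\]
\end{lemma}

\begin{proof}
Let $K=K(a;M)_c$. The cohomology $H$ of $K(a;M/\hbar M)$ is a finitely generated
graded module over $\mathcal O(\mathrm T^*Y)/(a)=\mathcal O(\mathrm T^*Y^0)[b]$. As
the $b_i$ have negative weights, $H_c$ is finitely generated over
$\mathcal O(\mathrm T^*Y^0)$, and its completion at $z$ is the weight $c$ part of
the completion of $H$.

Since $\mathrm H^k(K)/\hbar$ embeds in $H_c$, the graded Nakayama lemma for the
Rees grading shows that $\mathrm H^k(K)$ is finitely generated over $B_\hbar$.
Modulo $\hbar$-torsion, it is the Rees module of a good filtration of
$\mathrm H^kK(a;F)$. So the latter is finitely generated, and contains $z$ in its
singular support exactly when
$\widehat B[\hbar^{-1}]\otimes_{B_\hbar}\mathrm H^k(K)\ne0$.

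Now consider the map $\widehat B\otimes_{B_\hbar}K\to K(a;\widehat M)_c$ of complexes
of $\hbar$-torsion-free modules. By the first paragraph, it is a quasi-isomorphism
modulo $\hbar$. Both sides are derived $\hbar$-complete: the source has finitely
generated cohomology over $\widehat B$, and the target has $\hbar$-adically complete
terms. Hence the map is a quasi-isomorphism. Invert $\hbar$ and apply
\eqref{eq-homotopy}.
\end{proof}

\noindent
The next lemma is a formal version of non-characteristic restriction.

\begin{lemma}\label{lem-nonchar}
Let $1\le r\le n$, and let
$R=\widehat B[[a_1,\dots,a_r,b_{r+1},\dots,b_n]]\subset\widehat A$. Let $Q\ne0$ be
an $\hbar$-torsion-free $\widehat A$-module which is finitely generated over $R$.
Then $a_1$ is injective on $Q$, and $Q/a_1Q$ is not $\hbar$-torsion.
\end{lemma}

\begin{proof}
The ring $R$ is Noetherian, and $a_1$ is central in it. If $a_1v=0$ with $v\ne0$,
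then $a_1^kb_1^kv=k!\,\hbar^kv\ne0$ and $a_1^{k+1}b_1^kv=0$. The $R$-submodules
$\ker a_1^k$ would then increase strictly. So $a_1$ is injective.

Write a bar for reduction modulo $\hbar$. Let $\mathfrak p$ be a minimal prime of
the support of $\bar Q$ over $\widehat A/\hbar$. By Gabber's theorem \cite{Gabber},
$\mathfrak p$ is closed under the Poisson bracket. It contains a monic polynomial
in $b_1$ with coefficients in $\bar R$, because $\bar Q$ is finite over $\bar R$. If
$a_1\in\mathfrak p$, repeated application of $\{a_1,-\}=\partial/\partial b_1$ gives
$1\in\mathfrak p$. Thus $a_1\notin\mathfrak p$, and so $a_1$ lies in no minimal
prime of $\bar Q$ over $\bar R$.

The $\bar R$-module $\bar Q/a_1\bar Q$ is non-zero by Nakayama's lemma. Let
$\mathfrak q$ be a minimal prime of its support. Then $\bar Q_{\mathfrak q}$ has
dimension one, so the Euler characteristic of $K(a_1;\bar Q)_{\mathfrak q}$, taken
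with respect to length, is the multiplicity of $a_1$ on $\bar Q_{\mathfrak q}$. In
particular, it is positive.

Put $Q'=Q/a_1Q$. The complexes $K(a_1;\bar Q)$ and $K(\hbar;Q')$ have the same
cohomology, since both are quasi-isomorphic to $K(a_1,\hbar;Q)$. If $Q'$ were
$\hbar$-torsion, it would be a finite extension of the modules
$\hbar^jQ'/\hbar^{j+1}Q'$. These are quotients of $\bar Q/a_1\bar Q$, so they have
finite length at $\mathfrak q$, and $\hbar$ acts on them by zero. The Euler
characteristic would then vanish, a contradiction.
\end{proof}

\begin{para}[Proof of Theorem~\ref{thm-local}]
Assume first that $F$ is a coherent module. Part (i) follows from
Lemma~\ref{lem-completion}.

For (ii), the covectors $da_i$ form a basis of the dual of
$(T_z\mathrm T^*Y)_{<0}$. Renumber so that $da_1,\dots,da_r$ restrict to a basis of
the dual of $(T_zS)_{<0}$. Suppose that $v\in(T_zS)_{>0}$ is killed by
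$db_{r+1},\dots,db_n$. Isotropy gives
\[
  \sum_{i\le r}da_i(u)\,db_i(v)=0\qquad\text{for all } u\in(T_zS)_{<0},
\]
so $v=0$. Thus the map $S\to\mathrm T^*Y^0\times\mathbb A^n$ given by the projection
and by $a_1,\dots,a_r,b_{r+1},\dots,b_n$ is unramified at $z$. With $R$ as in
Lemma~\ref{lem-nonchar}, now allowing $r=0$, this means that
$R/\hbar\to\widehat{\mathcal O}_{S,z}$ is surjective. A power of the ideal of $S$
kills $\widehat M/\hbar$, so $\widehat M/\hbar$ is finite over $R/\hbar$. By
completeness, $\widehat M$ is generated over $R$ by finitely many weight vectors.

Set $Q_0=\widehat M$. For $1\le j\le r$, let $Q_j$ be $Q_{j-1}/a_jQ_{j-1}$ modulo
$\hbar$-torsion. It is a module over the formal Weyl algebra on the remaining
variables, and is finite over $R/(a_1,\dots,a_j)$. Applying
Lemma~\ref{lem-nonchar} $r$ times gives
\[
  K(a;\widehat M^\circ)\simeq K(a_{r+1},\dots,a_n;Q_r^\circ),
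  \qquad Q_r\neq0\iff\widehat M\ne0 .
\]
The module $Q_r$ is generated by finitely many weight vectors over
$\widehat B[[b_{r+1},\dots,b_n]]$, so its weights are bounded above. Hence
$a_{r+1},\dots,a_n$ act locally nilpotently on $Q_r^\circ$. By Kashiwara's lemma for
the Weyl algebra, $Q_r^\circ\simeq\C[b_{r+1},\dots,b_n]\otimes Q''$, where $Q''$ is
their joint kernel. The last Koszul complex is therefore quasi-isomorphic to $Q''$,
placed in degree $r-n$.

By Lemma~\ref{lem-completion} and \eqref{eq-koszul}, we have shown that
$z\notin\Sg(\mathrm H^k\HL F)$ for $k\ne r-n_+$, and that
$z\in\Sg(\mathrm H^{r-n_+}\HL F)$ exactly when $z\in\Sg(F)$.

Finally, an equivariant module is the union of its coherent submodules, which are
equivariant, and $\HL$ is continuous. Work modulo the Serre subcategories (S1) for
$z$, and consider the equivariant modules satisfying the hypothesis of (ii). On
these, only $\mathrm H^{r-n_+}\HL$ survives, so it is exact. It is then conservative,
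because it is so on coherent submodules. As $\HL$ has finite amplitude, (ii) follows
for complexes. Part (i) extends in the same way.\qed
\end{para}

\section{The case of smooth stacks}\label{sec-smooth}

\subsection{Filtrations and cotangent stacks}

\begin{para}[Graded and filtered points]
Let $\cY$ be a smooth stack, and let $\Theta=\mathbb A^1/\Gm$. We use the language
of \cite{HLinst,BHIK}, as recalled in \cite[\S3.1]{BPT}. An element $\lambda$ of the
rational component lattice $|\CL(\cY)|$ determines a connected component
$\cY_\lambda$ of the stack of maps $*/\Gm\to\cY$, and a connected component
$\cY_\lambda^+$ of the stack of maps $\Theta\to\cY$. These are smooth, and do not
change when $\lambda$ is scaled by a positive number. There are maps
\[
  \cY_\lambda\xleftarrow{\ \gr\ }\cY_\lambda^+\xrightarrow{\ \ev\ }\cY,
  \qquad \tot\colon\cY_\lambda\to\cY .
\]
The map $\ev$ is representable, and $\gr$ is smooth, of relative dimension
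$d_\lambda$, say. At a split filtration, the tangent complexes of $\cY_\lambda$ and
$\cY_\lambda^+$ are $(\mathbb T_\cY)_0$ and $(\mathbb T_\cY)_{\ge0}$.

Put $\cX=\mathrm T^*\cY$. Its graded and filtered points of type $\lambda$ are
\begin{equation}\label{eq-cotangent}
  \cX_\lambda=\mathrm T^*\cY_\lambda,\qquad
  \cX_\lambda^+=\bigl\{(u,\xi,\eta)\bigm| d\,\ev_u^*\,\xi=d\,\gr_u^*\,\eta\bigr\},
\end{equation}
where $u\in\cY^+_\lambda$, $\xi\in \mathrm T^*_{\ev(u)}\cY$ and
$\eta\in\mathrm T^*_{\gr(u)}\cY_\lambda$. Indeed, the pullback of $\mathbb T_\cY$ to
$\Theta$ is a filtered complex $T$, and the sections of its dual are
$(T/F^1T)^\vee=T^\vee\times_{(F^0T)^\vee}(\gr^0T)^\vee$. Note that $\eta$ is
determined by $u$ and $\xi$.
\end{para}

\begin{para}[Functors]
For a conical open substack $\cU\subset\cX$, let $\Dm(\cU)$ be the quotient of
$\D(\cY)$ by the objects whose singular support avoids $\cU$. By (S1), it inherits a
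$t$-structure, and the quotient functor is continuous. Define
\[
  \CT_\lambda=\gr_*\,\ev^![-d_\lambda],\qquad
  \Eis_\lambda=\ev_!\,\gr^*[d_\lambda],\qquad
  \Eis_{\lambda,*}=\ev_*\,\gr^*[d_\lambda].
\]
When it is defined, $\Eis_\lambda$ is left adjoint to $\CT_\lambda$.
\end{para}

\begin{para}[Charts]
A \emph{chart} through a graded point $*/\Gm\to\cY$ is a smooth morphism
$Y/\Gm\to\cY$, with $Y$ standard, together with a point $y\in Y^0$ inducing the
graded point. We write $f\colon Y\to\cY$, $f^0\colon Y^0\to\cY_\lambda$ and
$f^+\colon Y^+\to\cY^+_\lambda$ for the induced smooth maps. We write $r_-,r_0,r_+$
for the dimensions of the parts of negative, zero and positive weight of the
relative tangent space of $f$ at $y$. Thus $d_\lambda=n_+-r_+$.

Charts exist through every graded point. A smooth affine $Y$ is provided by
\cite[Theorem~1.1]{AHR}. After shrinking it, Luna's slice theorem gives a strongly
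\'etale map $Y\to T_yY=V^0\times V^+\times V^-$. A suitable saturated affine
neighbourhood of $(y,y)$ in $Y\times_{V^0}Y^0$ is then standard.

We call a morphism $\cW\to\cY$ \emph{locally projective} if every graded point,
trivial ones included, has a chart for which $Y\times_\cY\cW$ admits an equivariant
closed immersion into $Y\times\mathbb P(V)$ over $Y$, for some representation $V$.
\end{para}

\subsection{The decomposition}

\begin{para}[Admissible stratifications]\label{para-adm}
Let $\Gamma\subset|\CL(\cY)|$ be a subset with a partial order in which every element
has finitely many predecessors. For $\lambda\in\Gamma$, let
$\cZ_\lambda\subset\cX_\lambda$ be a conical open substack, possibly empty, and put
$\cS_\lambda=\gr^{-1}(\cZ_\lambda)\subset\cX_\lambda^+$. We call these data an
\emph{admissible stratification} if the following hold for all $\lambda\in\Gamma$.
\begin{enumerate}[label=(A\arabic*)]
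\item The maps $\ev\colon\cS_\lambda\to\cX$ are locally closed immersions whose
images partition $\cX$. For every upper set $I\subset\Gamma$, the union
$\cX_I=\bigcup_{\lambda\in I}\cS_\lambda$ is closed.
\item $\ev(\cX_\lambda^+\setminus\cS_\lambda)\subset\cX_{>\lambda}$.
\item The map $\ev\colon\cY_\lambda^+\to\cY$ factors as an open immersion
$j\colon\cY_\lambda^+\to\cW$ followed by a locally projective morphism $p$, and
$j_!\,\gr^*E$ is defined for all $E\in\D(\cY_\lambda)$. If
$u\in\cW\setminus\cY_\lambda^+$ and $dp_u^*\xi$ lies in the singular support of
$j_!\,\gr^*E$ or of $j_*\,\gr^*E$, then $\xi\in\cX_{>\lambda}$.
\item $\D(\cY)$ is generated by compact objects that are $!$-extended from
quasi-compact open substacks, and $\Eis_{\lambda,*}$ has a left adjoint.
\end{enumerate}
By (A3), the functor $\Eis_\lambda$ is defined. For an upper set $I$, let
$\D_I\subset\D(\cY)$ consist of the objects with singular support in $\cX_I$.

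Call $E\in\D(\cY_\lambda)$ \emph{unstable} if $\Sg(E)\cap\cZ_\lambda=\varnothing$.
Let $\sM_\lambda\subset\D(\cY_\lambda)^{\cp}$ consist of the compact objects $H$ with
$\Hom(H,E)=0$ for all unstable $E$.
\end{para}

\begin{theorem}\label{thm-main}
For an admissible stratification, the following hold.
\begin{enumerate}
\item For every upper set $I$, the category $\D_I$ is generated under colimits by the
images of $\Eis_\lambda$ for $\lambda\in I$.
\item The functors $\Eis_\lambda$ and $\CT_\lambda$ induce mutually inverse $t$-exact
equivalences
\[
  \Dm(\cZ_\lambda)\simeq\D_{\ge\lambda}/\D_{>\lambda}.
\]
\item The category $\Dm(\cZ_\lambda)$ is compactly generated, and the quotient functor
restricts to an equivalence $\sM_\lambda\simeq\Dm(\cZ_\lambda)^{\cp}$.
\item The functor $\Eis_\lambda$ is fully faithful on $\sM_\lambda$, and there is a
semiorthogonal decomposition
\[
  \D(\cY)^{\cp}=\bigl\langle\,\Eis_\lambda\sM_\lambda\bigm|\lambda\in\Gamma\,\bigr\rangle .
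\]
Morphisms from the term $\lambda$ to the term $\mu$ vanish unless $\mu\le\lambda$. The
terms indexed by an upper set $I$ generate $\D_I$ under colimits.
\end{enumerate}
\end{theorem}

\noindent
Passing to ind-completions gives a semiorthogonal decomposition of $\D(\cY)$ with
terms $\Dm(\cZ_\lambda)$, which preserves compact objects.

\begin{corollary}\label{cor-simple}
For a simple D-module $F$ on $\cY$, there is a least $\lambda$ such that $\Sg(F)$
meets $\cS_\lambda$. The simple D-modules with a given $\lambda$ are in bijection with
the simple D-modules on $\cY_\lambda$ whose singular support meets $\cZ_\lambda$.
\end{corollary}

\begin{para}
Let $\ell$ be a linear function and $q$ a quadratic norm on $\CL(\cY)$. A point of
$\cX$ is \emph{$\ell$-semistable} if it has no filtration of a type $\lambda$ with
$\ell(\lambda)>0$. On $\CL(\cY_\lambda)$ there is the linear function
$\ell_\lambda=\ell-q(\lambda,-)$.
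\end{para}

\begin{theorem}\label{thm-gms}
Let $\cY$ be smooth and quasi-compact, with a good moduli space. Given $\ell$ and $q$,
the non-empty loci $\cZ_\lambda=(\mathrm T^*\cY_\lambda)^{\ell_\lambda\hss}$ are finite
in number, and form an admissible stratification for the order in which $\lambda<\mu$
means $q(\lambda)<q(\mu)$. In particular,
\[
  \D(\cY)^{\cp}=\bigl\langle\,
  \Dm\bigl((\mathrm T^*\cY_\lambda)^{\ell_\lambda\hss}\bigr)^{\cp}
  \bigm|\lambda\in|\CL(\cY)|\,\bigr\rangle .
\]
\end{theorem}

\noindent
These three statements are proved in \S\ref{ss-pf-main}.

\subsection{Examples}

\begin{example}
Let $\cY=\mathbb A^n/\Gm$ with the scaling action, so that
$\cX=\{(y,\xi)\mid\langle y,\xi\rangle=0\}/\Gm$. For $\ell<0$, the unstable stratum is
$\{y=0\}$, and we obtain the usual recollement for $\mathbb P^{n-1}\subset\cY$. For
$\ell>0$, it is $\{\xi=0\}$, and $\Eis_\lambda$ is the pullback from $*/\Gm$. In this
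case the semistable locus does not come from an open substack of $\cY$.
\end{example}

\begin{example}[Quivers]
Let $\cY_d$ be the stack of representations of dimension $d$ of any quiver. Then
$\cX_d=\mathrm T^*\cY_d$ parametrizes modules over the preprojective algebra. For any
rational slope function, Theorem~\ref{thm-gms} decomposes $\D(\cY_d)^{\cp}$ into the
categories $\Dm(\cX_{d_1}^{\sst}\times\dots\times\cX_{d_k}^{\sst})^{\cp}$, where
$d=d_1+\dots+d_k$ has strictly decreasing slopes.
\end{example}

\subsection{Proof of the decomposition}\label{ss-pf-main}

We first compute constant terms in a chart. For $\Bun_G$ and charts given by level
structures, a comparison of this kind is used in \cite{DGct}.

\begin{lemma}\label{lem-chart}
For a chart through a point of $\cY_\lambda$, we have
$(f^0)^!\,\gr_*\simeq\pi_*(f^+)^![-2r_+]$. Hence $\gr_*$ is continuous,
$\gr_*\gr^*\simeq\mathrm{id}$, and
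\[
  (f^0)^!\CT_\lambda F\,[-r_0]\simeq\HL\bigl(f^!F[-\dim f]\bigr)[r_--n_+].
\]
\end{lemma}

\begin{proof}
By smooth base change and homotopy invariance, it suffices to show that
$Y^+\to\mathcal V=Y^0\times_{\cY_\lambda}\cY_\lambda^+$ is a bundle of affine spaces of
dimension $r_+$.

Let $T\to\mathcal V$ be a map from an affine scheme. It gives a map
$\Theta\times T\to\cY$. The scheme $Z=(\mathbb A^1\times T)\times_\cY Y$ is affine, is
smooth over $\mathbb A^1\times T$, and has a diagonal $\Gm$-action. The map $T\to Y^0$
gives a fixed section $s$ over $0\times T$. The fibre product $Y^+\times_{\mathcal V}T$
classifies equivariant sections of $Z\to\mathbb A^1\times T$ extending $s$. It is
therefore the locus $t=1$ in the attractor of $s$, where $t$ is the coordinate on
$\mathbb A^1$.

Locally on $T$, this attractor is the spectrum of a graded polynomial algebra over
$\mathcal O_T$ on $r_++1$ generators. By smoothness over $\mathbb A^1$, we may take $t$
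as one of the generators. The claim follows.
\end{proof}

\begin{lemma}\label{lem-isotropic}
Let $\cZ\subset\cX_\lambda$ be open, and suppose that $\cS=\gr^{-1}(\cZ)\to\cX$ is a
locally closed immersion. For a chart, put $S=Y\times_\cY\cS\subset\mathrm T^*Y$, and
let $z\in\mathrm T_y^*Y^0$ come from a point of $\cZ$. Then $\dim(T_zS)_{<0}=r_-$, and
$(T_zS)_{\ne0}$ is isotropic.
\end{lemma}

\begin{proof}
The point $z$ maps to a split filtration in $\cS$. Since $\cS$ is open in a stack of
maps from $\Theta$, its infinitesimal automorphisms and deformations at that point have
non-negative weights. The map $S\to\cS$ is a base change of $f$. So $(T_zS)_{<0}$ is
the negative part of the relative tangent space of $f$, of dimension $r_-$.

For the second claim, put
\[
  W=Y\times_\cY\cY_\lambda^+\times_{\cY_\lambda}Y^0,\qquad
  S'=Y\times_\cY\cS\times_{\cY_\lambda}Y^0 .
\]
These are algebraic spaces with diagonal $\Gm$-actions, and $W$ is smooth. The map
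$S'\to S$ is smooth and equivariant, and $z$ has a canonical fixed lift $z'$. By
\eqref{eq-cotangent}, there are equivariant maps $\xi\colon S'\to\mathrm T^*Y$ and
$\eta\colon S'\to\mathrm T^*Y^0$ which induce the same map $S'\to\mathrm T^*W$. The
Liouville forms of $\mathrm T^*Y$ and $\mathrm T^*Y^0$ therefore pull back to the same
K\"ahler $1$-form on $S'$. Differentiating, so do the two symplectic forms.

The action on $\mathrm T^*Y^0$ is trivial, so $d\eta$ kills $(T_{z'}S')_{\ne0}$. Hence
the image of this space in $T_z\mathrm T^*Y$, which is $(T_zS)_{\ne0}$, is isotropic.
\end{proof}

\begin{proposition}\label{prop-ct}
Let $\cY$ be any smooth stack, and let $F\in\D(\cY)$.
\begin{enumerate}
\item The functor $\CT_\lambda$ preserves local coherence, and
$\Sg(\CT_\lambda F)\subset\tot^{-1}\Sg(F)$ on $\C$-points.
\item Let $\cZ$ and $\cS$ be as in Lemma~\ref{lem-isotropic}, and suppose that
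$\Sg(F)\cap\cU\subset\cS$ for some open $\cU\supset\cS$. Then for all $z\in\cZ(\C)$ and
all $k$,
\[
  z\in\Sg(\mathrm H^k\CT_\lambda F)\iff\tot(z)\in\Sg(\mathrm H^kF).
\]
In particular, if $\Sg(F)$ meets $\cS$, then $\Sg(\CT_\lambda F)$ meets $\cZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Combine Theorem~\ref{thm-local} with Lemmas~\ref{lem-chart} and~\ref{lem-isotropic}.
For the last assertion, a point $s\in\cS(\C)$ specializes in $\cX$ to $\tot(\gr(s))$,
and $\Sg(F)$ is stable under specialization.
\end{proof}

\noindent
We now fix an admissible stratification.

\begin{proposition}\label{prop-eis}
Let $\lambda\in\Gamma$ and $E\in\D(\cY_\lambda)$.
\begin{enumerate}
\item We have $\Eis_\lambda E\in\D_{\ge\lambda}$. If $E$ is unstable, then
$\Eis_\lambda E\in\D_{>\lambda}$.
\item The cone of $\Eis_\lambda E\to\Eis_{\lambda,*}E$ lies in $\D_{>\lambda}$.
\item The cone of the unit $E\to\CT_\lambda\Eis_\lambda E$ is unstable.
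\end{enumerate}
\end{proposition}

\begin{proof}
Put $\widetilde E=j_!\,\gr^*E$. On $\cY_\lambda^+$, its singular support is
$d\,\gr^*\Sg(E)$. So \eqref{eq-cotangent}, (A2) and (A3) give the following.
\begin{itemize}
\item[$(*)$] If $u\in\cW$, $dp_u^*\xi\in\Sg(\widetilde E)$ and
$\xi\notin\cX_{>\lambda}$, then $u\in\cY_\lambda^+$, and $(u,\xi,\eta)\in\cS_\lambda$
for some $\eta\in\Sg(E)\cap\cZ_\lambda$.
\end{itemize}
Together with (S3), this proves (i). The cone of $j_!\,\gr^*E\to j_*\,\gr^*E$ is
supported on the boundary, so (A3) and (S3) prove (ii).

For (iii), let $z\in\cZ_\lambda(\C)$. Choose a chart through its base point such that
$W=Y\times_\cY\cW$ embeds equivariantly in $Y\times\mathbb P$, with $\mathbb P$ a
projective space. Regard the pullback of $\widetilde E$ to $W$ as an object on
$Y\times\mathbb P$. The maps $i$ and $jf^+$ define an equivariant closed immersion
$\delta\colon Y^+\to W$.

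By base change, $\ev^!p_*\widetilde E$ is the direct image of the $!$-pullback of
$\widetilde E$ to $\cY_\lambda^+\times_\cY\cW$. The unit is obtained by applying
$\gr_*$ to the inclusion of the part supported on the graph of $j$. By
Lemma~\ref{lem-chart}, the pullback of its cone to $Y^0$ is therefore, up to a shift,
the direct image of the $!$-restriction of $\widetilde E$ to
\[
  W'=(Y^+\times_YW)\setminus\delta(Y^+).
\]

Along $\delta(Y^0)$, the scheme $W$ is smooth. There the relative tangent complex of
$W\to Y$ is that of $\ev$ at a split filtration, so it has only negative weights.
Hence the fixed locus and the attractor of $W$ at $\delta(Y^0)$ are smooth, of
dimensions $\dim Y^0$ and $\dim Y^+$. It follows that $\delta(Y^0)$ is a connected
component of the fixed locus $W^0$, and that its attractor is $\delta(Y^+)$.

Filter $W'$ by the Bia\l ynicki-Birula cells of $\mathbb P$. The cone becomes a finite
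extension of direct images, along the projections $Y^0\times\mathbb P_k^0\to Y^0$, of
objects $H_k$. Here $\mathbb P_k^0$ runs through the fixed components of $\mathbb P$,
and $H_k$ is the summand supported on $W^0\setminus\delta(Y^0)$ of the hyperbolic
localization of $\widetilde E$ to $Y^0\times\mathbb P^0_k$.

Suppose that $z$ lies in the singular support of the cone. Apply (S3) to these
projections, and then Proposition~\ref{prop-ct}(i) to $(Y\times\mathbb P)/\Gm$. We
obtain a point $u\ne\delta(y)$ in the fibre $W_y$ such that
$dp_u^*(\tot z)\in\Sg(\widetilde E)$. Since $\tot z\in\cS_\lambda$, statement $(*)$
shows that $u$ defines a point of the fibre of $\cS_\lambda\to\cX$ over $\tot z$. So
does $\delta(y)$. This contradicts the fact that $\cS_\lambda\to\cX$ is a monomorphism.
\end{proof}

\begin{para}[Proof of Theorem~\ref{thm-main}(i) and (ii)]
For $\lambda\in I$, the image of $\Eis_\lambda$ lies in $\D_I$ by
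Proposition~\ref{prop-eis}(i). For (i), it remains to show that a non-zero $F\in\D_I$
has $\CT_\lambda F\ne0$ for some $\lambda\in I$. Take $\lambda$ minimal such that
$\Sg(F)$ meets $\cS_\lambda$, and apply Proposition~\ref{prop-ct}(ii) with
$\cU=\bigcup_{\mu\le\lambda}\cS_\mu$.

For (ii), the adjoint pair descends to the quotients by
Propositions~\ref{prop-ct}(i) and~\ref{prop-eis}(i). The unit is invertible by
Proposition~\ref{prop-eis}(iii). The right adjoint is conservative and $t$-exact by
Proposition~\ref{prop-ct}(ii).\qed
\end{para}

\begin{para}[Proof of Theorem~\ref{thm-main}(iii) and (iv)]
\emph{Semiorthogonality and full faithfulness.} The functor $\Eis_\lambda$ preserves
compactness, as $\CT_\lambda$ is continuous. Let $H\in\sM_\lambda$. By adjunction,
Propositions~\ref{prop-ct}(i) and~\ref{prop-eis}(iii) give
\begin{align}
  \Hom(\Eis_\lambda H,F)&=0
    &&\text{if } \Sg(F)\cap\cS_\lambda=\varnothing,\label{eq-so}\\
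  \Hom(\Eis_\lambda H,\Eis_\lambda E)&\simeq\Hom(H,E)
    &&\text{for all } E\in\D(\cY_\lambda).\label{eq-ff}
\end{align}
By Proposition~\ref{prop-eis}(i), \eqref{eq-so} applies to $F=\Eis_\mu E$ unless
$\mu\le\lambda$.

\emph{Generation.} Let $F$ be compact. By (A4), there is a quasi-compact open
$\cY'\subset\cY$ such that $F$ is left orthogonal to all objects vanishing on $\cY'$.
The quasi-compact stack $\mathrm T^*\cY'$ is covered by the strata in a finite lower
set. Hence $F$ is left orthogonal to $\D_J$ for an upper set $J$ with finite
complement. We show by induction on $|\Gamma\setminus J|$ that such an $F$ is a finite
extension of objects of the terms. If $J=\Gamma$, then $F=0$.

Otherwise, let $\lambda$ be maximal in $\Gamma\setminus J$, so that
$\D_{>\lambda}\subset\D_J$. Let $H$ be the image of $F$ under the left adjoint of
$\Eis_{\lambda,*}$. It is compact, because $\Eis_{\lambda,*}$ is continuous. By
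Proposition~\ref{prop-eis}(ii),
\begin{equation}\label{eq-corep}
  \Hom(F,\Eis_\lambda E)\simeq\Hom(F,\Eis_{\lambda,*}E)\simeq\Hom(H,E).
\end{equation}
For unstable $E$, the left-hand side vanishes by Proposition~\ref{prop-eis}(i). So
$H\in\sM_\lambda$.

The identity of $H$ gives a map $F\to\Eis_\lambda H$, with compact fibre $F'$. By
\eqref{eq-so}, $F'$ is left orthogonal to $\D_J$. By \eqref{eq-ff} and
\eqref{eq-corep}, it is left orthogonal to the image of $\Eis_\lambda$. By part (i), it
is then left orthogonal to $\D_{J\cup\{\lambda\}}$, and the induction hypothesis
applies to it.

\emph{Upper sets.} Let $I$ be an upper set. Let $\mathcal A$ and $\mathcal B$ be
generated under colimits by the terms indexed by $I$ and by $\Gamma\setminus I$. Then
$\mathcal A\subset\D_I\subset\mathcal B^\perp$ by \eqref{eq-so}. The extensions of an
object of $\mathcal A$ by an object of $\mathcal B$ thus form a stable subcategory
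closed under colimits. It contains all compact objects, so it is $\D(\cY)$. Therefore
\begin{equation}\label{eq-upper}
  \mathcal A=\D_I=\mathcal B^\perp ,
\end{equation}
which completes (iv).

\emph{The summands.} By its definition, $\sM_\lambda$ is idempotent complete and maps
fully faithfully to $\Dm(\cZ_\lambda)^{\cp}$. It remains to see that it generates
$\Dm(\cZ_\lambda)$. Suppose that $\Hom(\sM_\lambda,E)=0$. By \eqref{eq-so} and
\eqref{eq-ff}, $\Eis_\lambda E$ is right orthogonal to every term $\mu\not>\lambda$. By
\eqref{eq-upper}, it lies in $\D_{>\lambda}$. So $E$ is unstable by part (ii).\qed
\end{para}

\begin{para}[Proof of Corollary~\ref{cor-simple}]
Let $\lambda$ be minimal such that $\Sg(F)$ meets $\cS_\lambda$, and let $F'$ be the
cone of the counit $\Eis_\lambda\CT_\lambda F\to F$. By
Proposition~\ref{prop-eis}(iii), $\CT_\lambda F'$ is unstable. So $\Sg(F')$ avoids
$\cS_\lambda$, by Proposition~\ref{prop-ct}(ii) with
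$\cU=\bigcup_{\mu\le\lambda}\cS_\mu$. The map
$\mathrm H^0\Eis_\lambda\CT_\lambda F\to F$ is then non-zero, hence surjective, and
$F\in\D_{\ge\lambda}$.

By Theorem~\ref{thm-main}, $\Dm(\cZ_\lambda)$ is a $t$-exact quotient of both
$\D_{\ge\lambda}$ and $\D(\cY_\lambda)$, and both quotient functors have left and right
adjoints. In each case, intermediate extension identifies the simple objects of the
quotient with the simple objects that are not killed \cite[Proposition~1.4.26]{BBD}.\qed
\end{para}

\begin{para}[Proof of Theorem~\ref{thm-gms}]\label{para-pf-gms}
The stack $\cX$ is affine over $\cY$, so it has a good moduli space. For such a stack,
the following is known; see \cite[Theorem~4.1.3]{HLder} and \cite[\S2.6]{IN}. Every
point has a unique rational filtration maximizing $\ell(\lambda)-\frac12q(\lambda)$,
and the maximum is $\frac12q(\lambda)$. A filtration of type $\lambda$ is this
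maximizer if and only if its associated graded is $\ell_\lambda$-semistable. Finitely
many types occur, the loci $\{q(\lambda)\le c\}$ are open, and the strata with
$q(\lambda)=c$ are closed substacks of this open locus.

This gives (A1). For (A2), a filtration of type $\lambda\in\Gamma$ has value
$\frac12q(\lambda)$. If it is not the maximizer, then the maximizer has larger norm.

For (A3), take $\cW=\cY_\lambda^+$, so that there is no boundary. \'Etale locally over
the good moduli space, $\cY=U/H$ with $U$ affine and $H$ reductive, compatibly with
filtered points \cite[Lemmas~3.4.5 and~3.4.6]{BPT}. The pullback of $\cY_\lambda^+$ to
$U$ is a finite disjoint union of $H$-invariant closed subschemes of schemes
$U\times H/P$, with $P$ parabolic. So $\ev$ is locally projective.

For (A4), the stacks $\cY$ and $\cY_\lambda$ are quasi-compact \cite[\S3.1.5]{BPT}. By
\cite[\S\S8--10]{DGfin}, their categories of D-modules are compactly generated,
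$\mathbb D$ preserves compact objects, and the compact objects are the coherent ones
that are \emph{safe}. The maps $\ev$ and $\gr$ are safe, so $\ev^!$ and $\gr_*$ preserve
safety by the projection formula. By Proposition~\ref{prop-ct}(i), $\CT_\lambda$
therefore preserves compactness. Since $\ev$ is proper,
$\Eis_{\lambda,*}=\Eis_\lambda$ commutes with $\mathbb D$. The continuous extension of
$\mathbb D\CT_\lambda\mathbb D$ is then left adjoint to it.\qed
\end{para}

\subsection{Wall-crossing}

\begin{theorem}\label{thm-wall}
Let $\cY=U/H$, where $U$ is a smooth affine variety and $H$ is connected reductive. For
rational characters $\theta,\theta'$ of $H$ and all small rational $\varepsilon>0$,
there is an equivalence
\[
  \Dm\bigl(\cX^{(\theta+\varepsilon\theta')\hss}\bigr)\simeq
  \Dm\bigl(\cX^{(\theta-\varepsilon\theta')\hss}\bigr).
\]
In particular, the categories $\Dm(\cX^{\theta\hss})$, for $\theta$ in the interiors of
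the GIT chambers, are all equivalent.
\end{theorem}

\begin{proof}
Let $\cU=\cX^{\theta\hss}$, and let $\cU_\pm$ be the two loci in the statement. We use
standard facts from GIT. The stack $\cU$ has a good moduli space, and $\cU_\pm$ is its
$(\pm\theta')$-semistable locus. A filtration of a point of $\cU$ stays in $\cU$ exactly
when $\theta(\lambda)=0$. For such $\lambda$, we thus have
$\ev^{-1}\cU=\gr^{-1}\cU_\lambda$, where $\cU_\lambda=\tot^{-1}\cU$. By (S3) and
Proposition~\ref{prop-ct}(i), the pair $(\Eis_\lambda,\CT_\lambda)$ descends to
$\Dm(\cU_\lambda)$ and $\Dm(\cU)$.

Let $\Sigma_\pm=\{\lambda\mid\theta(\lambda)=0,\ \pm\theta'(\lambda)>0\}$, and let
$\mathcal K_\pm$ be the kernel of $\Dm(\cU)\to\Dm(\cU_\pm)$. It contains the images of
$\Eis_\lambda$ for $\lambda\in\Sigma_\pm$. These generate it, by the proof of
Theorem~\ref{thm-main}(i) applied to the stratification of $\cU$ that $\pm\theta'$
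defines as in \S\ref{para-pf-gms}. Hence
\[
  \mathcal K_\pm^\perp=\{F\mid\Sg(\CT_\lambda F)\cap\cU_\lambda=\varnothing
  \text{ for all }\lambda\in\Sigma_\pm\}.
\]

Put $\mathcal C=\Dm(\cU)^{\cp}$ and $\mathcal C_\pm=\mathcal C\cap\mathcal K_\pm$. Apply
Theorem~\ref{thm-gms} to $\theta$ and to $\theta\pm\varepsilon\theta'$. It shows that
$\mathcal C$ is the quotient of $\D(\cY)^{\cp}$ by its $\theta$-unstable objects, that
$\mathcal C_\pm$ generates $\mathcal K_\pm$, and that
$\mathcal C=\langle\mathcal C_\pm,{}^\perp\mathcal C_\pm\rangle$ with
$\mathcal C/\mathcal C_\pm\simeq\Dm(\cU_\pm)^{\cp}$. Verdier duality preserves singular
supports, so it acts on $\mathcal C$ and preserves $\mathcal C_\pm$. Both orthogonals of
$\mathcal C_\pm$ are therefore equivalent to $\Dm(\cU_\pm)^{\cp}$.

By Braden's theorem for D-modules \cite{DGbr}, conjugating $\HL$ by $\mathbb D$ gives
hyperbolic localization for the inverse action. By Lemma~\ref{lem-chart},
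$\Sg(\CT_\lambda\mathbb DF)=\Sg(\CT_{-\lambda}F)$ for compact $F$. As
$\Sigma_-=-\Sigma_+$, we get
${}^\perp\mathcal C_+=\mathbb D(\mathcal C_+^\perp)=\mathcal C_-^\perp$. Now take
ind-completions. For the last assertion, join two generic characters by a segment, along
which the semistable locus changes finitely many times.
\end{proof}

\section{The case of \texorpdfstring{$G$}{G}-bundles}\label{sec-bun}

\subsection{The decomposition}

\begin{para}[Harder--Narasimhan types]
Fix a maximal torus and a Borel subgroup of $G$. A dominant rational cocharacter $\nu$
determines a standard parabolic $P_\nu=L_\nu N_\nu$. The \emph{slope} of an $L$-bundle
$\cE$ is the central rational cocharacter $\nu$ of $L$ with
$\deg\cE(\chi)=\langle\chi,\nu\rangle$ for all characters $\chi$ of $L$.

Let $\Gamma$ be the set of dominant $\nu$ that are slopes of $L_\nu$-bundles. Write
$\nu\le\mu$ if $\langle\chi,\nu\rangle\le\langle\chi,\mu\rangle$ for all dominant weights
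$\chi$. The elements of $\Gamma$ have bounded denominators, so each has finitely many
predecessors. In the notation of \cite[\S4.4.8]{BPT}, $\Gamma$ is the disjoint union of
the sets $\pi_1(L)^{\mathrm{free}}_+$, and its central elements form
$\pi_1(G)^{\mathrm{free}}$.

For $\nu\in\Gamma$, with $P=P_\nu$ and $L=L_\nu$, the components of slope $\nu$ form a
diagram
\[
  \Bun_L(\nu)\longleftarrow\Bun_P(\nu)\longrightarrow\Bun_G ,
\]
which defines $\Eis_\nu$ and $\CT_\nu$. Let $\sM_\nu\subset\D(\Bun_L(\nu))^{\cp}$ be
defined as in \S\ref{para-adm}, using $\cZ_\nu=\Higgs_L(\nu)^{\sst}$.
\end{para}

\begin{theorem}\label{thm-bun}
The Harder--Narasimhan stratification of $\Higgs_G$ is admissible over each connected
component of $\Bun_G$. Thus Theorem~\ref{thm-main} and Corollary~\ref{cor-simple} hold for
$\Bun_G$. In particular,
\[
  \D(\Bun_G)^{\cp}=\bigl\langle\,\Eis_\nu\sM_\nu\bigm|\nu\in\Gamma\,\bigr\rangle,
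  \qquad
  \sM_\nu\simeq\Dm(\Higgs_{L_\nu}(\nu)^{\sst})^{\cp}.
\]
\end{theorem}

\begin{corollary}\label{cor-cusp}
The functor $\D(\Bun_G)\to\Dm(\Higgs_G^{\sst})$ is fully faithful on cuspidal objects.
\end{corollary}

\begin{proof}
A cuspidal object is killed by $\CT_\nu$ for all non-central $\nu$. By
Theorem~\ref{thm-main}(i), it is right orthogonal to the kernel of the functor.
\end{proof}

\subsection{Proof of the decomposition}

\begin{para}[The strata]\label{para-hn}
Let $\cY$ be a connected component of $\Bun_G$. The kernel of $\pi_1(L)\to\pi_1(G)$ is
torsion-free, so at most one component of $\Bun_L(\nu)$ lies over $\cY$. It is the stack
of graded points $\cY_\nu$ for the central cocharacter $\nu$ of $L$. The stacks
$\cY_\nu^+$ and $\cX_\nu^+$ parametrize the corresponding $P$-bundles and $P$-Higgs
bundles.

We use two known facts. First, every $G$-Higgs bundle $(\cE,\phi)$ has a unique
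$\mu\in\Gamma$ and a unique Higgs reduction to $P_\mu$ whose Levi quotient is semistable of
slope $\mu$ \cite{DP}. These reductions form a $\Theta$-stratification \cite[\S4]{HZ}, so
each $\cS_\mu\to\cX$ is a locally closed immersion. Second, in characteristic zero, a
semistable $L$-Higgs bundle induces a semistable Higgs vector bundle in every irreducible
representation of $L$ \cite{AB,BP}.

Let $V_\chi$ be the irreducible representation of $G$ with highest weight $\chi$. By these
facts, the filtration of $V_\chi$ by $\mu$-weights induces the Harder--Narasimhan
filtration of the Higgs bundle $\cE(V_\chi)$. Its maximal destabilizing subbundle is
therefore $\cE_{P_\mu}(V_\chi^{N_\mu})$, of slope $\langle\chi,\mu\rangle$. The maximal
slope is upper semicontinuous in families, so the loci $\{\mu\le\nu\}$ are open. This
proves (A1).

Condition (A4) consists of two theorems of Drinfeld and Gaitsgory: compact generation by
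$!$-extensions \cite{DGcg}, and the existence of a left adjoint to $\Eis_{\nu,*}$
\cite[Theorem~1.2.3]{DGct}.
\end{para}

\begin{para}[Drinfeld's compactification]\label{para-drinfeld}
Fix $\nu$, and write $P=LN$. Assume for now that $[G,G]$ is simply connected. Let
$\cW=\widetilde{\Bun}_P(\nu)$ be the stack of \cite[\S1.3]{BG}. Its points are triples
$u=(\cE,\cE_L,\kappa)$, where $\cE_L$ has slope $\nu$, and $\kappa$ is a system of
injections of sheaves
\[
  \kappa_V\colon\cE_L(V^N)\longrightarrow\cE(V),
\]
one for each representation $V$ of $G$, satisfying the Pl\"ucker relations. Such a point
defines a $P$-reduction of $\cE$ away from finitely many points of $C$. The open substack
where all $\kappa_V$ are subbundles is $\Bun_P(\nu)$.

The map $p\colon\cW\to\Bun_G$ is representable and proper. It is also locally projective.
Indeed, choose $V$ such that $V^N$ has stabilizer $P$ and is a faithful representation of
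$L$. The image of $\kappa_V$ then determines the generic reduction and $\cE_L$. So the map
from $\cW$ to the relative Quot scheme of $\cE(V)$ is finite. Thus $p$ has a relatively
ample line bundle over each quasi-compact open substack, and its pullback to any chart is
equivariant.

Let $\overline{\gr}\colon\cW\to\Bun_L(\nu)$ be the projection. The $!$-extension
$j_!\underline\C$ of the constant sheaf is universally locally acyclic with respect to
$\overline{\gr}$ \cite[Theorem~5.1.5]{BG}. As shown in \cite[\S1.1]{DGct}, it follows that
$j_!\,\gr^*E$ is defined for every $E$, and that up to a shift,
\begin{equation}\label{eq-ula}
  j_!\,\gr^*E\simeq j_!\underline\C\otimes^!\overline{\gr}^{\,!}E .
\end{equation}
\end{para}

\noindent
Estimates for the singular support of $j_!\underline\C$ appear in \cite[\S5.3]{Lin} and
\cite{FK}. We need the following statement for arbitrary $E$. It comes from the familiar
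equivariance under the loop group of $N$ at a general point of $C$.

\begin{lemma}\label{lem-generic}
Let $\widetilde E$ be $j_!\,\gr^*E$ or $j_*\,\gr^*E$. Let $u=(\cE,\cE_L,\kappa)\in\cW$, and
let $\phi$ be a Higgs field on $\cE$ with $dp_u^*\phi\in\Sg(\widetilde E)$. Then $\phi$
preserves the generic $P$-reduction defined by $u$.
\end{lemma}

\begin{proof}
Choose a point $x\in C$ at which $\kappa$ is non-degenerate, with local coordinate $t$. Let
$\cW_x\subset\cW$ be the open substack where $\kappa$ is non-degenerate at $x$. Let
$\widehat\cW_x\to\cW_x$ be the $P[[t]]$-torsor of trivializations of the $P$-bundle on the
formal disc.

Let $\gamma$ be a positive integral multiple of $\nu$. For $k\ge0$, put
$N_k=t^{-k\gamma}N[[t]]\,t^{k\gamma}$ and $P_k=L[[t]]\ltimes N_k$. The group $P_k$ contains
$P[[t]]$, and acts on $\widehat\cW_x$ by regluing. The map
\[
  h_k\colon\cW_x=\widehat\cW_x/P[[t]]\longrightarrow\widehat\cW_x/P_k
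\]
is a smooth morphism of algebraic stacks, with fibre $N_k/N[[t]]$.

Regluing by $N_k$ changes neither $\cE_L$ nor the degeneracy locus of $\kappa$. So
$\overline{\gr}$ and the open substack $\Bun_P(\nu)$ both descend along $h_k$. By smooth
base change and \eqref{eq-ula}, $\widetilde E|_{\cW_x}$ is a pullback along $h_k$. By (S2),
$dp_u^*\phi$ vanishes on the relative tangent space of $h_k$.

The map from this tangent space to $\mathrm H^1(C,\cE(\mathfrak g))$ sends a vector
$v\in\operatorname{Lie}N_k$ to its \v{C}ech class. Its pairing with $\phi$ is
$\operatorname{Res}_x\langle\phi,v\rangle$. Letting $k$ grow, this residue vanishes for all
$v\in\mathfrak n((t))$. So $\phi$ takes values in $\mathfrak n^\perp=\mathfrak p$ on the
punctured disc, and hence generically on $C$.
\end{proof}

\begin{lemma}\label{lem-slope}
Let $u\in\cW$, and let $\phi$ preserve the generic reduction defined by $u$. Then the type
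$\mu$ of $(\cE,\phi)$ satisfies $\mu\ge\nu$. If $\mu=\nu$, then $u$ lies in $\Bun_P(\nu)$
and is the Harder--Narasimhan reduction.
\end{lemma}

\begin{proof}
For a dominant weight $\chi$, the bundle $\cE_L(V_\chi^N)$ has slope
$\langle\chi,\nu\rangle$, and its saturation in $\cE(V_\chi)$ is a Higgs subbundle. By
\S\ref{para-hn}, $\langle\chi,\nu\rangle\le\langle\chi,\mu\rangle$.

If $\mu=\nu$, each $\cE_L(V_\chi^N)$ is already saturated and has the maximal slope. It is
then contained in the maximal destabilizing subbundle, which has the same rank. So the two
agree for all $\chi$, and the reductions coincide.
\end{proof}

\begin{para}[Proof of Theorem~\ref{thm-bun}]
We have checked (A1) and (A4). Lemma~\ref{lem-slope}, applied to points of $\Bun_P(\nu)$,
gives (A2). Condition (A3) follows from \S\ref{para-drinfeld} and
Lemmas~\ref{lem-generic} and~\ref{lem-slope}.

For general $G$, choose a central extension $G'\to G$ by a torus $Z$ with $[G',G']$ simply
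connected. Then $\Bun_{G'}\to\Bun_G$ is a $\Bun_Z$-torsor, and we put
$\cW=\widetilde{\Bun}_{P'}/\Bun_Z$ as in \cite[\S7]{Sch}. Properness, (A2), and the
assertions about $j_!$ and $j_*$ in (A3) can be checked after this smooth base change. For
local projectivity, use the same representation $V$ of $G$. The Quot map is still finite,
because $L'\to\mathrm{GL}(V^N)\times G'/[G',G']$ is finite, and $\kappa$ is invertible on
characters of $G'$.\qed
\end{para}

\subsection{Geometric Langlands}

\begin{para}[The spectral decomposition]
For $\nu\in\Gamma$, let $\rho_\nu$ be the half sum of the positive coroots of $G$ that are
not coroots of $L_\nu$, and put
\[
  \nu^\sharp=\nu+(2g-2)\rho_\nu .
\]
We regard central cocharacters of $L$ as characters of $L^\vee$. We write
$\sW_{L^\vee}(\chi)$ for the window subcategory denoted
$\sW_{\Conn_{L^\vee},\,\mathcal N}(\chi)$ in \cite{BPT}, and $\star_\nu$ for pull-push along
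$\Conn_{L_\nu^\vee}\leftarrow\Conn_{P_\nu^\vee}\to\Conn_{G^\vee}$. By
\cite[Theorem~4.3.3 and Example~4.4.4]{BPT},
\begin{equation}\label{eq-bpt}
  \Coh(\Conn_{G^\vee})=\bigl\langle\,
  \star_\nu\,\sW_{L_\nu^\vee}(-\nu^\sharp)\bigm|\nu\in\Gamma\,\bigr\rangle ,
\end{equation}
with terms of smaller norm further to the right. The term $\nu$ lies in the orthogonal
summand of $\mathrm Z(G^\vee)^\circ$-weight $-w$, where $w$ is the projection of $\nu$ to
the centre. The rightmost term of that summand is $\sW_{G^\vee}(-w)$.
\end{para}

\begin{para}[The Langlands equivalence]
Fix a square root of $K_C$, and use it to identify half-twisted D-modules with ordinary
ones. We use the following properties of the equivalences $\mathbb L$ of \cite{GLC}. The
second is the compatibility with Eisenstein series, proved in part~III of that series and
stated there for the negative parabolics.
\begin{enumerate}[label=(L\arabic*)]
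\item $\mathbb L_G$ takes the objects supported in slope $w$ to the objects of
$\mathrm Z(G^\vee)^\circ$-weight $-w$.
\item $\mathbb L_G\circ\Eis_\nu\simeq\star_\nu\circ\mathbb L_{L_\nu}\circ\tau_\nu$. Here
$\tau_\nu\colon\D(\Bun_{L_\nu}(\nu))\simeq\D(\Bun_{L_\nu}(\nu^\sharp))$ is translation by
the central bundle $(2\rho_\nu)(K_C^{1/2})$, up to a cohomological shift and a twist by a
rank one local system.
\end{enumerate}
The signs agree with the Whittaker normalization. For regular $\nu$, the vacuum Whittaker
coefficient of $\Eis_\nu$ vanishes unless $-\nu^\sharp$ is a sum of positive coroots. The
same holds for the global sections of $\star_\nu$ on objects of weight $-\nu^\sharp$.
\end{para}

\begin{theorem}\label{thm-langlands}
For every connected reductive $G$, every genus, and every $\nu\in\Gamma$,
\[
  \mathbb L_G(\Eis_\nu\sM_\nu)=\star_\nu\,\sW_{L_\nu^\vee}(-\nu^\sharp).
\]
In particular, for every $w\in\pi_1(G)^{\mathrm{free}}$, the inverse of $\mathbb L_G$
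followed by microlocalization is an equivalence
\[
  \sW_{G^\vee}(-w)\xrightarrow{\ \sim\ }\Dm(\Higgs_G(w)^{\sst})^{\cp}.
\]
\end{theorem}

\begin{proof}
We use induction on the semisimple rank. Let $\nu$ be non-central, so that $L=L_\nu$ is a
proper Levi subgroup. Translation by a central bundle preserves semistability of $L$-Higgs
bundles, and shifts and rank one local systems do not change singular supports. Hence
$\tau_\nu$ takes $\sM_\nu$ to the category $\sM_{\nu^\sharp}$ defined for the group $L$, in
which $\nu^\sharp$ is central. By induction, $\mathbb L_L$ takes this category to
$\sW_{L^\vee}(-\nu^\sharp)$. Now (L2) proves the claim for $\nu$.

Let $w$ be central. By (L1), $\mathbb L_G$ identifies $\D(\Bun_G(w))^{\cp}$ with the summand
of weight $-w$. By Theorem~\ref{thm-bun}, $\sM_w$ is the left orthogonal of the non-central
terms in the first category. By \eqref{eq-bpt}, $\sW_{G^\vee}(-w)$ is the left orthogonal of
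the non-central terms in the second. These terms have just been matched, so
$\mathbb L_G(\sM_w)=\sW_{G^\vee}(-w)$. The last assertion follows from
Theorem~\ref{thm-bun}.
\end{proof}

\begin{corollary}\label{cor-spectral}
Let $I\subset\Gamma$ be an upper set, and let $F\in\D(\Bun_G)$. Every Higgs bundle in
$\Sg(F)$ has Harder--Narasimhan type in $I$ if and only if $\mathbb L_GF$ lies in the
subcategory generated under colimits by the terms of \eqref{eq-bpt} indexed by $I$.
Moreover, two terms of \eqref{eq-bpt} whose indices are incomparable in the dominance order
are mutually orthogonal.
\end{corollary}

\begin{proof}
Transport Theorem~\ref{thm-main}(iv) along Theorem~\ref{thm-langlands}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for
algebraic stacks}, Ann.\ of Math.\ 191 (2020).

\bibitem{AB} B.~Anchouche and I.~Biswas, \emph{Einstein--Hermitian connections on polystable
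principal bundles over a compact K\"ahler manifold}, Amer.\ J.\ Math.\ 123 (2001).

\bibitem{GLC} D.~Arinkin, D.~Beraldo, J.~Campbell, L.~Chen, J.~F\ae rgeman, D.~Gaitsgory,
K.~Lin, S.~Raskin and N.~Rozenblyum (in various combinations), \emph{Proof of the geometric
Langlands conjecture I--V}, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem{AGK} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and
Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric
Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem{BP} V.~Balaji and A.~J.~Parameswaran, \emph{Tensor product theorem for Hitchin
pairs: an algebraic approach}, Ann.\ Inst.\ Fourier 61 (2011).

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers},
Ast\'erisque 100 (1982).

\bibitem{BL} R.~Bezrukavnikov and I.~Losev, \emph{Etingof conjecture for quantized quiver
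varieties}, arXiv:1309.1716.

\bibitem{Braden} T.~Braden, \emph{Hyperbolic localization of intersection cohomology},
Transform.\ Groups 8 (2003).

\bibitem{BPW} T.~Braden, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical
symplectic resolutions I: local and global structure}, Ast\'erisque 384 (2016).

\bibitem{BG} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent.\
Math.\ 150 (2002).

\bibitem{BHIK} C.~Bu, D.~Halpern-Leistner, A.~Ib\'a\~nez N\'u\~nez and T.~Kinjo,
\emph{Intrinsic Donaldson--Thomas theory I: component lattices of stacks}, preprint (2025).

\bibitem{BPT} C.~Bu, T.~P\u{a}durariu and Y.~Toda, \emph{Semiorthogonal decompositions for
stacks}, arXiv:2605.25976.

\bibitem{DP} A.~Dey and R.~Parthasarathi, \emph{On Harder--Narasimhan reductions for Higgs
principal bundles}, Proc.\ Indian Acad.\ Sci.\ Math.\ Sci.\ 115 (2005).

\bibitem{DGfin} V.~Drinfeld and D.~Gaitsgory, \emph{On some finiteness questions for
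algebraic stacks}, Geom.\ Funct.\ Anal.\ 23 (2013).

\bibitem{DGbr} V.~Drinfeld and D.~Gaitsgory, \emph{On a theorem of Braden}, Transform.\
Groups 19 (2014).

\bibitem{DGcg} V.~Drinfeld and D.~Gaitsgory, \emph{Compact generation of the category of
D-modules on the stack of $G$-bundles on a curve}, Camb.\ J.\ Math.\ 3 (2015).

\bibitem{DGct} V.~Drinfeld and D.~Gaitsgory, \emph{Geometric constant term functor(s)},
Selecta Math.\ 22 (2016).

\bibitem{FK} J.~F\ae rgeman and M.~Kj\ae rsgaard, \emph{Local constancy of the Betti
automorphic category over the moduli of curves}, arXiv:2610.12384.

\bibitem{HZ} A.~Fernandez Herrero and S.~Zhang, \emph{Meromorphic Hodge moduli spaces for
reductive groups in arbitrary characteristic}, arXiv:2307.16755.

\bibitem{Gabber} O.~Gabber, \emph{The integrability of the characteristic variety}, Amer.\
J.\ Math.\ 103 (1981).

\bibitem{HLinst} D.~Halpern-Leistner, \emph{On the structure of instability in moduli
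theory}, arXiv:1411.0627.

\bibitem{HLder} D.~Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the
$D$-equivalence conjecture}, arXiv:2010.01127.

\bibitem{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{D-modules, perverse sheaves, and
representation theory}, Birkh\"auser, 2008.

\bibitem{IN} A.~Ib\'a\~nez N\'u\~nez, \emph{Refined Harder--Narasimhan filtrations in moduli
theory}, preprint (2023).

\bibitem{Lin} K.~Lin, \emph{Poincar\'e series and miraculous duality}, preprint (2022).

\bibitem{LoW} I.~Losev, \emph{Finite-dimensional representations of W-algebras}, Duke Math.\
J.\ 159 (2011).

\bibitem{LoWC} I.~Losev, \emph{Wall-crossing functors for quantized symplectic resolutions:
perversity and partial Ringel dualities}, arXiv:1604.06678.

\bibitem{McC} J.~C.~McConnell, \emph{The Noetherian property in complete rings and modules},
J.\ Algebra 12 (1969).

\bibitem{MN} K.~McGerty and T.~Nevins, \emph{Morse decomposition for D-module categories on
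stacks}, arXiv:1402.7365.

\bibitem{PT} T.~P\u{a}durariu and Y.~Toda, \emph{The Dolbeault geometric Langlands
conjecture via limit categories}, arXiv:2508.19624.

\bibitem{Sch} S.~Schieder, \emph{The Harder--Narasimhan stratification of the moduli stack
of $G$-bundles via Drinfeld's compactifications}, Selecta Math.\ 21 (2015).

\bibitem{Toda} Y.~Toda, \emph{Semiorthogonal decompositions of limit categories for
symmetric stacks}, arXiv:2611.33771.

\end{thebibliography}

\end{document}
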